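\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[hidelinks]{hyperref}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\def\str#1{\mathbf{#1}}
\def\V{\mathcal V}
\def\Z{\mathbb Z}
\def\wt{\widetilde}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alt}{Alt}

\begin{document}

\title{Extension property for partial automorphisms of tournaments}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the class of all finite tournaments has the extension property for partial automorphisms (EPPA), and even coherent EPPA. This answers a question of Herwig and Lascar and implies that the generic tournament has ample generics. More generally, we determine when a set of partial permutations extends to a group of odd order, or to a finite solvable group. We also show that EPPA fails for directed graphs with no independent set of size $k\geq 3$ and for double covers of tournaments, which settles the remaining cases among homogeneous directed graphs.
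\end{abstract}
\maketitle

\section{Introduction}
A \emph{partial automorphism} of a structure $\str A$ is an isomorphism between two of its substructures. A structure $\str B$ is an \emph{EPPA-witness} for its substructure $\str A$ if each partial automorphism $f$ of $\str A$ extends to an automorphism $\Psi(f)$ of $\str B$. The witness is \emph{coherent}~\cite{SS} if one can arrange that $\Psi(gf)=\Psi(g)\Psi(f)$ whenever the range of $f$ is the domain of $g$. A class of finite structures has \emph{(coherent) EPPA} if it contains a (coherent) EPPA-witness for each of its members. Our \emph{directed graphs} have no loops and no pairs of opposite edges. A \emph{tournament} is a directed graph in which any two distinct vertices are adjacent.

Hrushovski~\cite{Hru} proved EPPA for graphs, and the general theorems of Herwig and Lascar~\cite{HL} and of Hubi\v cka, Kone\v cn\'y and Ne\v set\v ril~\cite{HKN} give it for many further classes. They do not apply to tournaments, whose automorphism groups have odd order. Herwig and Lascar asked in 2000 whether tournaments have EPPA, and showed that this is equivalent to a statement about the pro-odd topology on free groups. Huang, Pawliuk, Sabok and Wise~\cite{HPSW} verified that statement for cyclic subgroups, and Etedadialiabadi and Gao~\cite{EG} recently did so for certain two-generated subgroups. The general question is listed as open in~\cite{EG,HK,Kon}.

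Hubi\v cka, Jahel, Kone\v cn\'y and Sabok~\cite{HJKS} proved EPPA for $n$-partite and for semigeneric tournaments. In particular, every finite tournament has an EPPA-witness which is a multipartite tournament. Its parts are large, and they asked whether there are witnesses whose independent sets have bounded size. We show that size one is possible.

\begin{theorem}\label{thm:main}
The class of all finite tournaments has coherent EPPA.
\end{theorem}

A countable structure with automorphism group $G$ has \emph{ample generics} if, for every $n$, the action of $G$ on $G^n$ by simultaneous conjugation has a comeagre orbit.

\begin{corollary}\label{cor:ample}
The generic tournament has ample generics. Its automorphism group has the small index property and contains a dense locally finite subgroup.
\end{corollary}

We deduce Theorem~\ref{thm:main} from a result about permutation groups. An \emph{extension-closed pseudovariety} is a class of finite groups closed under subgroups, homomorphic images and extensions. Groups of odd order and finite solvable groups are the main examples.

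\begin{theorem}\label{thm:perm}
Let $\V$ be an extension-closed pseudovariety which contains $\Z_q$ for all but finitely many primes $q$. The following are equivalent for a set $\mathcal P$ of partial permutations of a finite set $A$:
\begin{enumerate}
\item\label{perm:1} There is $G\in\V$ acting on a finite set $\Omega\supseteq A$ such that every member of $\mathcal P$ is a restriction of an element of $G$.
\item\label{perm:2} For every $S\subseteq A$, the group of those permutations of $S$ which are restrictions of products of members of $\mathcal P\cup\mathcal P^{-1}$ belongs to $\V$.
\end{enumerate}
\end{theorem}

The \emph{pro-$\V$ topology} on a group $F$ has as a basis the cosets of the normal subgroups $N$ with $F/N\in\V$.

\begin{corollary}\label{cor:free}
Let $\V$ be as in Theorem~\ref{thm:perm}, and let $H$ be a finitely generated subgroup of a free group $F$ of finite rank.
\begin{enumerate}
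\item $H$ is pro-$\V$ closed if and only if, for every $K\leq F$ such that $K/(K\cap H)$ is finite, the permutation group induced by $K$ on this coset space belongs to $\V$.
\item If $H$ is malnormal then it is pro-$\V$ closed.
\item If membership in $\V$ is decidable then the pro-$\V$ closure of $H$ is computable.
\end{enumerate}
\end{corollary}

In particular, pro-solvable closures are computable. This was left open in~\cite{RZ,MSW}, where pro-$p$ and pro-nilpotent closures were computed. Some assumption on the primes is needed, since there is a finitely generated malnormal subgroup which is closed in no pro-$p$ topology~\cite{HPSW}.

\subsection{Homogeneous directed graphs}
As explained in~\cite{HJKS}, EPPA remained undecided in three cases of Cherlin's classification of homogeneous directed graphs~\cite{Che}. Tournaments are one of them. In the other two the answer is negative (double covers are defined in Section~\ref{sec:neg}).

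\begin{theorem}\label{thm:neg}
For every $k\geq 3$, the class of all finite directed graphs with no independent set of size $k$ does not have EPPA. Neither does the class of all finite double covers of tournaments, or the class of their substructures.
\end{theorem}

\subsection{Outline of the proof}
Following Stallings~\cite{Sta}, we view partial permutations as an immersion of graphs. The task is then to find a cover, built from groups in $\V$, on which the points can be named consistently. A random tower of cyclic covers gives a naming whose errors lie in small clusters far from each other. If no two points travel together for long, which corresponds to malnormality, such errors can be repaired one name at a time using Paley tournaments. This is done in Section~\ref{sec:one}. In Section~\ref{sec:height} we handle the general case by induction on the number of points which can travel together indefinitely.

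\section{Warm-up: systems of partial bijections}\label{sec:systems}
Throughout Sections~\ref{sec:systems}--\ref{sec:height} we fix $\V$ as in Theorem~\ref{thm:perm} and an odd prime $p$ with $\Z_p\in\V$. \emph{Graphs} are finite and may have loops and multiple edges. Each edge can be traversed in two directions, $e\colon x\to y$ and $\bar e\colon y\to x$. A walk is \emph{reduced} if no $e$ is immediately followed by $\bar e$. The \emph{ball} $B(x,r)$ is the subgraph induced on the vertices at distance at most $r$ from $x$.

\subsection{Systems}
A \emph{system} $\Gamma$ over a graph $X$ consists of a finite set $\Gamma_x$ (a \emph{fibre}) for each vertex $x$ and a partial bijection $\Gamma_e$ from $\Gamma_x$ to $\Gamma_y$ for each $e\colon x\to y$, such that $\Gamma_{\bar e}=\Gamma_e^{-1}$. Elements of fibres are \emph{points}. We regard $\Gamma$ as a graph on the disjoint union of the fibres, with an edge over $e$ from $u$ to $\Gamma_e(u)$. Its restriction to a subgraph $Y\subseteq X$ is denoted by $\Gamma|Y$. A walk in $X$ \emph{carries} a point if the composition of its partial bijections is defined at that point. The \emph{width} of an edge is the number of points it carries.

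A \emph{tuple} is a non-empty sequence of distinct points of one fibre. The $k$-tuples form a system $\Gamma^{(k)}$ over $X$, and the \emph{type} of a $k$-tuple is its connected component in $\Gamma^{(k)}$. The \emph{height} of $\Gamma$ is the least $h\geq0$ such that $\Gamma^{(h+1)}$ is a forest. Thus the height is at most $h$ if and only if, for some $\rho\geq1$, no reduced walk of length $\rho$ carries $h+1$ points.

The group $\Sym(k)$ acts on the types of $k$-tuples by permuting coordinates. We call $\Gamma$ \emph{admissible} if the stabiliser of every type belongs to $\V$. Note that the stabiliser of the type of $(u_1,\ldots,u_k)$ is isomorphic to the group of permutations of $\{u_1,\ldots,u_k\}$ induced by closed walks.

\begin{observation}\label{obs:adm}
Let $\Gamma$ be admissible and let $\Delta$ be a system over any graph. Suppose that types of $\Gamma$ can be assigned to the non-isolated tuples of $\Delta$ so that the assignment preserves length, is constant on components and commutes with permutations of coordinates. Then $\Delta$ is admissible.
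\end{observation}
\begin{proof}
The type of an isolated tuple has trivial stabiliser. The stabiliser of any other type is contained in the stabiliser of the assigned type of $\Gamma$.
\end{proof}

\begin{definition}
A \emph{realisation} of $\Gamma$ consists of a group $G\in\V$ acting on a finite set $\Omega$, injections $\iota_x\colon\Gamma_x\to\Omega$, and elements $g_e\in G$ with $g_{\bar e}=g_e^{-1}$, such that
$$g_e\iota_x(u)=\iota_y(\Gamma_e(u))$$
whenever $e\colon x\to y$ carries $u$. A \emph{naming} is a realisation with $G$ trivial, that is, a function on points which is injective on fibres and constant on components.
\end{definition}

Our goal is to show that every admissible system is realisable.

\subsection{Covers}
Given $G\in\V$ and elements $g_e\in G$ with $g_{\bar e}=g_e^{-1}$, form the graph on $V(X)\times G$ with an edge $(x,a)\to(y,g_ea)$ for each $e\colon x\to y$ and $a\in G$. By a \emph{cover} of $X$ we always mean a graph $\wt X$, not necessarily connected, obtained by finitely many such steps.

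A system $\Gamma$ pulls back to a system $\wt\Gamma$ over $\wt X$ by copying fibres and partial bijections. We write $\wt Y$ for the preimage of $Y\subseteq X$. The \emph{$\Gamma$-type} of a tuple of $\wt\Gamma$ is the type of its projection. Namings, realisations, admissibility and upper bounds on the height (with the same $\rho$) pass to pullbacks.

The \emph{homology cover} is obtained by taking $G=\Z_p^{E(X)}$, choosing a direction of each edge $e$, and letting $g_e$ be the corresponding basis vector. A walk from $(x,a)$ to $(y,b)$ in it projects to a walk whose signed edge count modulo $p$ is $b-a$. In particular, a cycle projects to a closed reduced walk which is not a cycle, and so is longer than the girth of $X$. By iterating, we get covers of arbitrarily large girth.

A \emph{morphism} of systems over $X$ is a map of graphs which commutes with the projections to $X$.

\begin{lemma}\label{lem:basic}
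Let $\Gamma$ be a system over $X$.
\begin{enumerate}
\item\label{b:name} If $\Gamma|Y$ is realisable then $\wt\Gamma|\wt Y$ has a naming for some cover $\wt X$ of $X$.
\item\label{b:cover} If $\wt\Gamma$ is realisable for some cover then so is $\Gamma$.
\item\label{b:union} A disjoint union of finitely many realisable systems over $X$ is realisable.
\item\label{b:sep} If $\Gamma$ has two morphisms to realisable systems which together separate the points of each fibre, then $\Gamma$ is realisable.
\item\label{b:easy} If all widths are at most one, or if the edges of positive width form a forest, then $\Gamma$ is realisable.
\end{enumerate}
\end{lemma}
\begin{proof}
For (\ref{b:name}), take the cover given by the elements $g_e$ of the realisation, with $g_e=1$ outside $Y$. Give the copy of $u$ over $(x,a)$ the name $a^{-1}\iota_x(u)$.

For (\ref{b:cover}), it suffices to treat one step, given by $G$ and $(g_e)$. Let $K$, $\Omega$, $\iota_{x,a}$ and $k_{e,a}$ realise $\wt\Gamma$. The wreath product $K\wr G\in\V$ acts on $\Omega^G$. Send $u\in\Gamma_x$ to $(\iota_{x,a}(u))_{a\in G}$, and let $e$ act by $f\mapsto f'$, where $f'(g_ea)=k_{e,a}f(a)$.

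For (\ref{b:union}) and (\ref{b:sep}), let the product of the groups act on the disjoint union, respectively the product, of the sets. In the first case of (\ref{b:easy}), use the regular action of a large cyclic group from $\V$. In the second, name each point by its component.
\end{proof}

\subsection{Names which determine types}
The next proof uses valuation functions, as in~\cite{HKN,HJKS}.

\begin{lemma}\label{lem:val}
If $\Gamma|Y$ is realisable, then there are a cover $\wt X$ of $X$ and a naming of $\wt\Gamma|\wt Y$ such that tuples with the same sequence of names have the same $\Gamma$-type.
\end{lemma}
\begin{proof}
First pass to a cover in which $\wt\Gamma|\wt Y$ has a naming $\nu$ with values in a finite set $N$. Encode the types of $\Gamma$ by distinct elements of some $\Z_q\in\V$. Let $\mathcal I$ be the set of non-empty injective sequences from $N$. For a point $u$ over $\wt Y$ define $\chi_u\colon\mathcal I\to\Z_q$ as follows: if $u$ is the first entry of a (necessarily unique) tuple with names $I$, then $\chi_u(I)$ is the $\Gamma$-type of this tuple, and otherwise $\chi_u(I)=0$.

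Let $G\in\V$ be the group of all families $(a_i)_{i\in N}$ of functions $a_i\colon\mathcal I\to\Z_q$ such that $\sum_{i\in I}a_i(I)=0$ for every $I\in\mathcal I$. It acts on $N\times\Z_q^{\mathcal I}$ by $(i,\chi)\mapsto(i,\chi+a_i)$. We claim that $u\mapsto(\nu(u),\chi_u)$ extends to a realisation of $\wt\Gamma|\wt Y$. An edge $e$ of $\wt Y$ prescribes $a_i$ exactly for the names $i$ of the points it carries. If it carries all the names from $I$, then the equation for $I$ holds because $e$ preserves $\Gamma$-types. Otherwise the equation has a free variable, which occurs in no other equation. This proves the claim.

Apply the construction from Lemma~\ref{lem:basic}(\ref{b:name}) to this realisation. A tuple with new names $(i_1,\chi_1),\ldots,(i_k,\chi_k)$ has $\Gamma$-type $\sum_j\chi_j((i_1,\ldots,i_k))$, because this sum is $G$-invariant.
\end{proof}

\subsection{Edges of width two}
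For a prime $q\equiv3\pmod 4$, the \emph{Paley tournament} on $\mathbb F_q$ has an edge from $x$ to $y$ if $y-x$ is a non-zero square. Every finite tournament embeds into it once $q$ is large enough. This is the character sum argument of Graham and Spencer~\cite{GS}: by Weil's bound, any prescribed orientation towards $k$ given vertices is attained by $q/2^k+O_k(\sqrt q)$ vertices.

The maps $z\mapsto az+b$ with $a$ a non-zero square form a solvable group of odd order $q(q-1)/2$, which is transitive on vertices and on edges. It belongs to $\V$ if $q$ is large and congruent to $-1$ modulo every odd prime $r$ with $\Z_r\notin\V$. By Dirichlet's theorem there are arbitrarily large primes $q\equiv 3\pmod 4$ of this kind.

\begin{lemma}\label{lem:paley}
Let $\Gamma$ have height at most one. Let $Y\subseteq X$ contain all vertices and all edges of width at least three. If $\Gamma|Y$ is realisable then so is $\Gamma$.
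\end{lemma}
\begin{proof}
No pair $(u,v)$ has the same type as $(v,u)$. Indeed, a closed walk exchanging $u$ and $v$ is not null-homotopic, so its powers would reduce to arbitrarily long reduced walks carrying both points. Hence we can choose exactly one from each two mutually reverse types of pairs.

Take the cover and the naming from Lemma~\ref{lem:val}. Draw an edge from a name $i$ to a name $j$ if some pair with names $(i,j)$ has a chosen $\Gamma$-type. As names determine $\Gamma$-types, there are no opposite edges. Complete this directed graph to a tournament and embed it into a Paley tournament whose group, as above, lies in $\V$. For $e$ in $\wt Y$ put $g_e=1$. Any other edge $e$ carries at most two points and preserves the orientation between their names, so a suitable $g_e$ exists by transitivity. Lemma~\ref{lem:basic}(\ref{b:cover}) finishes the proof.
\end{proof}

\section{Systems of height one}\label{sec:one}
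This section is devoted to the base case of our induction.

\begin{prop}\label{prop:one}
Every system of height at most one is realisable.
\end{prop}

\subsection{Making errors sparse}
An \emph{$n$-labelling} of a system is a function from its points to $[n]=\{1,\ldots,n\}$ which is injective on fibres. An edge of the base graph is \emph{bad} if it carries some point to a point with a different label. It is essential that in the following lemma $n$ and $s$ do not depend on $R$.

\begin{lemma}\label{lem:sparse}
For every system $\Gamma$ over $X$ there are $n,s\geq1$ with the following property. For every $R$ there are a cover $\wt X$ of girth greater than $2R+1$ and an $n$-labelling of $\wt\Gamma$ such that every ball of radius $R$ contains fewer than $s$ bad edges.
\end{lemma}
\begin{proof}
Choose $n\geq\max(5,p)$ so that all fibres have at most $n-2$ points. As $p$-cycles generate $\Alt(n)$, there is a sequence $\tau_1,\ldots,\tau_\ell$ of $p$-cycles such that every element of $\Alt(n)$ has the form $\tau_\ell^{a_\ell}\cdots\tau_1^{a_1}$ with $a_j\in\Z_p$. Extend the sequence periodically, and choose $s$ so that
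\begin{equation}\label{eq:s}
p^\ell(1-p^{-\ell})^s<1.
\end{equation}

Given $R$, let $X_0$ be a cover of girth greater than $2R+1$. Identify each fibre over $X_0$ with a subset of $[n]$, and extend the partial bijection of each edge $e$ to some $\alpha_e\in\Alt(n)$, with $\alpha_{\bar e}=\alpha_e^{-1}$. Lifts of $e$ inherit $\alpha_e$. A choice of $\gamma_x\in\Alt(n)$ for every vertex $x$ defines a labelling, in which $u$ over $x$ has label $\gamma_x(u)$. Call $e\colon x\to y$ \emph{settled} if $\gamma_y\alpha_e=\gamma_x$. Settled edges are not bad.

Start with $\gamma_x=1$ on $X_0$ and construct random covers $X_1,X_2,\ldots$ as follows. For the edges $e$ of $X_{j-1}$ sample independent uniform $\xi_e\in\Z_p$, with $\xi_{\bar e}=-\xi_e$. Let $X_j$ be the $\Z_p$-cover of $X_{j-1}$ given by $g_e=0$ if $e$ is settled and $g_e=\xi_e$ otherwise. Put $\gamma_{(x,a)}=\tau_j^a\gamma_x$. Then lifts of settled edges are settled. We perform $m$ \emph{rounds} of $\ell$ steps each, so that the final graph has vertex set $V(X_0)\times\Z_p^{\ell m}$.

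Fix an element $z=(x,a_1,\ldots,a_{\ell m})$ of this set, and let $T$ be the tree $B(x,R)\subseteq X_0$. Direct its edges away from $x$ and order them by distance from $x$, breaking ties arbitrarily. In each $X_j$ consider the lift of $T$ through $(x,a_1,\ldots,a_j)$. It contains a lift $(y,a_1(y),\ldots,a_j(y))$ of each vertex $y$ and a lift $e_j$ of each edge $e$. Write $\xi_j(e)$ for the value sampled at $e_{j-1}$. These lifts are distinct edges determined by the earlier steps, so all the $\xi_j(e)$ are independent and uniform. For $e\colon y\to y'$ in $T$ we have
$$a_j(y')=\begin{cases}a_j(y)&\text{if $e_{j-1}$ is settled},\\ a_j(y)+\xi_j(e)&\text{otherwise}.\end{cases}$$

Fix such an $e$, and condition on the values $\xi_j(f)$ for all $j$ and all edges $f$ preceding $e$. By the displayed recursion, this determines all $a_j(y)$, and also which lifts of the preceding edges are settled. Consider one round, and condition also on the values $\xi_j(e)$ from the earlier rounds. By the choice of $\tau_1,\ldots,\tau_\ell$, there are exponents $a_j(y')$ for this round which would make the lift of $e$ settled at its end. With probability $p^{-\ell}$, the values $\xi_j(e)$ in this round equal the required differences $a_j(y')-a_j(y)$. In that event the lift of $e$ is settled at the end of the round: either it becomes settled earlier and remains so, or it receives exactly these exponents.

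Hence $e_{\ell m}$ is unsettled with conditional probability at most $(1-p^{-\ell})^m$. Any $s$ given edges of $T$ therefore all have unsettled final lifts with probability at most $(1-p^{-\ell})^{ms}$. The final lift of $T$ is $B(z,R)$, so the probability that some ball of radius $R$ contains $s$ unsettled edges is at most
$$|V(X_0)|\,p^{\ell m}\,|E(X_0)|^s\,(1-p^{-\ell})^{ms}.$$
By~\eqref{eq:s}, this is less than one for large $m$.
\end{proof}

\subsection{Repairing sparse errors}
The idea of the next lemma is to cut off the points with one name at some distance from the errors. Merging all the other points on each cut edge reduces its width to two, so that Lemma~\ref{lem:paley} can restore the cut. The merging only affects a bounded neighbourhood of the errors, and there is one name fewer to deal with.

\begin{lemma}\label{lem:repair}
Let $\rho\geq1$ and $n\geq0$, and put $\kappa_n=5\rho(n+1)$. Let $\Gamma$ be a system over $X$, and let $B(c,r_c)$, $c\in C$, be balls such that the larger balls $T_c=B(c,r_c+\kappa_n)$ are pairwise disjoint trees. Let $O$ be the subgraph induced on the vertices outside all $B(c,r_c)$. Suppose that $\Gamma|O$ has a naming with values in $[n]$, and that no reduced walk of length $\rho$ in $O$ carries two points. Then $\Gamma$ is realisable.
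\end{lemma}
\begin{proof}
We use induction on $n$. If $n=0$ then the fibres over $O$ are empty, so the edges of positive width form a forest and Lemma~\ref{lem:basic}(\ref{b:easy}) applies. Let $n\geq1$.

The \emph{level} of a vertex of $T_c$, or of a point over it, is the distance of this vertex from $c$. A \emph{strand} is a component of $\Gamma|T_c$. It projects isomorphically onto a subtree of $T_c$. A strand is \emph{inner} if it has a point of level at most $r_c$. Every other strand lies over $O$ and so has a single name.

Fix $d\in\{\rho+1,3\rho+1\}$ and put $\lambda_c=r_c+d$. A \emph{cut edge} is an edge of $T_c$ between levels $\lambda_c$ and $\lambda_c+1$ which carries a point that has name $n$ and lies on an inner strand. We call the remaining strands over this edge its \emph{companions}. We need two facts about them.
\begin{enumerate}
\item[(a)] A companion has no point of level at most $\lambda_c-\rho$. Otherwise it would share with the inner strand the path from level $\lambda_c$ down to level $\lambda_c-\rho>r_c$, which lies in $O$. In particular, a companion is not inner, and its name is not $n$.
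\item[(b)] Two distinct companions, possibly of different cut edges, do not lie over a common vertex of level at least $\lambda_c+\rho$. Otherwise they would share the path from this vertex down to level $\lambda_c$.
\end{enumerate}

Consider the smallest equivalence on strands under which any two companions of the same cut edge are equivalent. The projections of the strands in one class have connected union, which is thus a subtree of $T_c$. Replace each class by a single strand over this subtree. By (a) and (b), this identifies points only at levels strictly between $\lambda_c-\rho$ and $\lambda_c+\rho$. In particular, the edges outside the trees $T_c$ are unaffected, and we get a system $\Gamma'$ over $X$ with a morphism $\Gamma\to\Gamma'$. The ranges of affected levels for the two values of $d$ are disjoint. By Lemma~\ref{lem:basic}(\ref{b:sep}), it is therefore enough to realise $\Gamma'$ for each $d$.

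Let $Y$ be $X$ with the cut edges removed. We verify the hypotheses of Lemma~\ref{lem:paley} for $\Gamma'$ and $Y$. By construction, cut edges have width at most two in $\Gamma'$.

Put $r'_c=r_c+5\rho$, so that $T_c=B(c,r'_c+\kappa_{n-1})$. Let $O'$ be the subgraph induced on the vertices outside all $B(c,r'_c)$, and note that $\Gamma'|O'=\Gamma|O'$. A reduced walk can stay in a tree $T_c$ only for a bounded time, and to leave $T_c$ from $B(c,r'_c)$ it must traverse a path of length $\rho$ in $O'$. So every sufficiently long reduced walk has a segment of length $\rho$ in $O'$. Hence $\Gamma'$ has height at most one.

It remains to realise $\Gamma'|Y$. Let $\Delta$ consist of all points over $O$ with name $n$, except for those which lie on an inner strand at level at most $\lambda_c$. By (a), the points of $\Delta$ were not identified with anything. An edge of $\Gamma'$ can leave $\Delta$ only along an inner strand, from level $\lambda_c+1$ to level $\lambda_c$, and then it lies over a cut edge. Thus $\Gamma'|Y$ is the disjoint union of the system on $\Delta$ and the system $\Delta'$ on the remaining points.

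The first has fibres of size at most one, so it is realisable. Regard $\Delta'$ as a system over $X$ in which cut edges carry nothing. Over $O'$ it consists of the points of $\Gamma$ with names in $[n-1]$. So it is realisable by the induction hypothesis, applied to the balls $B(c,r'_c)$. By Lemma~\ref{lem:basic}(\ref{b:union}), $\Gamma'|Y$ is realisable.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:one}]
Choose $\rho\geq1$ so that no reduced walk of length $\rho$ carries two points, and take $n$ and $s$ from Lemma~\ref{lem:sparse}. Put $\kappa=\kappa_n$, $r(j)=4^j\kappa$ and $R=r(2s)+\kappa$. Take the cover and the labelling which Lemma~\ref{lem:sparse} gives for this $R$.

We group the bad edges into clusters so that a cluster with $j$ edges lies in a designated ball of radius $r(j)$. Start with singletons. Suppose that the balls of two clusters, of sizes $j\geq j'$, intersect after their radii are increased by $\kappa$. Then merge the clusters and keep the centre of the first one. This is possible because
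$$r(j)+2\kappa+2r(j')\leq 4r(j)\leq r(j+j').$$
No cluster ever reaches size $s$, since the first one to do so would have size less than $2s$ and so would lie in a ball of radius $R$.

When the process stops, the enlarged balls are pairwise disjoint. They are trees because their radii are at most $R$. Outside the designated balls the labelling is a naming. Now apply Lemma~\ref{lem:repair} and Lemma~\ref{lem:basic}(\ref{b:cover}).
\end{proof}

\section{Systems of arbitrary height}\label{sec:height}
In this section we prove Theorem~\ref{thm:perm}. Our notion of height is a version of the height of a subgroup from~\cite{GMRS}. The plan of lowering it by passing to a quotient is borrowed from the work of Agol, Groves and Manning on hyperbolic groups~\cite{AGM}, although we use none of their results.

\subsection{Gluing two realisations}
\begin{lemma}\label{lem:glue}
Let $h\geq2$, and assume that all admissible systems of height less than $h$ are realisable. Let $\Gamma$ be an admissible system over a union of two subgraphs $X=X_1\cup X_2$. Suppose that $\Gamma|X_1$ and $\Gamma|X_2$ are realisable, and that each component of $\Gamma^{(h)}$ lies over $X_1$ or over $X_2$. Then $\Gamma$ is realisable.
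\end{lemma}
\begin{proof}
We may assume that $X_1$ and $X_2$ contain all vertices. Applying Lemma~\ref{lem:val} twice, we get a cover $\wt X$ and namings $\nu_i$ of $\wt\Gamma|\wt X_i$, for $i=1,2$, each of which determines $\Gamma$-types.

\medskip
\emph{Step 1: Reduction to the case where $X_1$ and $X_2$ have no common edge.}
Let $X^*=X_1^*\cup X_2^*$ be obtained from $\wt X$ by collapsing each component $C$ of $\wt X_1\cap\wt X_2$ to a vertex and discarding its edges. Let $\Gamma^*_C$ be the set of components of $\wt\Gamma|C$. For $x\in C$, the natural map $\wt\Gamma_x\to\Gamma^*_C$ is injective because $\nu_1$ is a naming. So the partial bijections of the remaining edges define a system $\Gamma^*$ over $X^*$. A realisation of $\Gamma^*$ gives one of $\wt\Gamma$, with $g_e=1$ on the discarded edges, and hence one of $\Gamma$.

We check that $\Gamma^*$ satisfies the hypotheses of the lemma. Both $\nu_i$ descend to functions on the points of $\Gamma^*$, though these need not be injective on fibres. The values of $\nu_i$ split $\Gamma^*|X_i^*$ into a disjoint union of systems in which all widths are at most one. Thus $\Gamma^*|X_i^*$ is realisable.

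Every non-isolated tuple of $\Gamma^*$ is the image of a tuple of $\wt\Gamma$. The $\Gamma$-type of the latter is determined by $\nu_1$, so it does not depend on the choice of the preimage. This assignment of types is constant on components and commutes with permutations. So $\Gamma^*$ is admissible by Observation~\ref{obs:adm}. Finally, a component of $h$-tuples of $\Gamma^*$ whose assigned type lies over $X_i$ itself lies over $X_i^*$.

\medskip
\emph{Step 2: The case where $X_1$ and $X_2$ have no common edge.}
With $\wt X$ and $\nu_i$ chosen as at the start, let $\widehat X=\widehat X_1\cup\widehat X_2$ be the homology cover of $\wt X$. Pull $\wt\Gamma$ back to $\widehat\Gamma$, together with the namings.

Form a new graph by replacing each component $C$ of each $\widehat X_i$ with a star: remove the edges of $C$, add a new vertex $v_C$, and add an edge $x\to v_C$ for every vertex $x$ of $C$. Each old vertex now has degree two. Define a system $\Sigma$ over this graph. Its fibre at an old vertex $x$ is $\widehat\Gamma_x$, its fibre at $v_C$ is the set of components of $\widehat\Gamma|C$, and the edge $x\to v_C$ sends every point to its component. These maps are injective. A realisation of $\Sigma$ gives one of $\widehat\Gamma$: to an edge $x\to y$ of $C$ assign the product of the group elements along $x\to v_C\to y$. As in Step 1, the namings determine a $\Gamma$-type for every non-isolated tuple of $\Sigma$, so $\Sigma$ is admissible. It remains to show that $\Sigma^{(h)}$ is a forest.

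Let $\bar u=(u_1,\ldots,u_h)$ be a tuple over an old vertex $(x,a)$, where $x$ is a vertex of $\wt X$. Choose $i$ so that the $\Gamma$-type of $\bar u$ lies over $X_{3-i}$, and let $C$ be the component of $\widehat X_i$ containing $(x,a)$. We claim that the neighbour of $\bar u$ over $v_C$ is a leaf.

Suppose that a tuple $\bar w$ over $(y,b)\in C$ has the same neighbour. For each $j$ there is a walk from $u_j$ to $w_j$ in $\widehat\Gamma|C$. It projects to a walk from $x$ to $y$ in $\wt X_i$ with signed edge count $b-a$ modulo $p$, each edge of which carries a point named $\nu_i(u_j)$. An edge in the support of $b-a$ occurs in all $h$ of these walks. It therefore carries a tuple with the same names, and hence the same $\Gamma$-type, as $\bar u$. Such an edge lies over both $X_i$ and $X_{3-i}$, which is impossible. Thus $b-a=0$. The boundary of the chain $b-a$ is $y-x$, so $x=y$. Since $\bar w$ and $\bar u$ have the same names, they are equal, and the claim follows.

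A cycle in $\Sigma^{(h)}$ would pass through a tuple over an old vertex and through both of its neighbours. By the claim there is no such cycle. So $\Sigma$ has height less than $h$ and is realisable.
\end{proof}

\subsection{The induction}
\begin{prop}\label{prop:all}
Every admissible system is realisable.
\end{prop}
\begin{proof}
Let $\Gamma$ be an admissible system of height $h$ over $X$. By Proposition~\ref{prop:one} and induction, we may assume that $h\geq2$ and that admissible systems of smaller height are realisable.

Let $\Theta$ be the system of $h$-element subsets of the fibres of $\Gamma$. Two distinct $h$-sets contain at least $h+1$ points, so for some $\rho\geq1$ no reduced walk of length $\rho$ carries two points of $\Theta$. Let $M$ be the largest size of a fibre of $\Theta$, and put $L=M^2\rho$.

Enlarge $\Theta$ to a system $\Theta^+$ by doing the following $L$ times: for every point $u$ over a vertex $x$ and every $e\colon x\to y$ which does not carry $u$, add a new point over $y$ as the image of $u$. This attaches trees of depth at most $L$ to $\Theta$. So a reduced walk in $\Theta^+$ between two points of $\Theta$ stays in $\Theta$, and any reduced walk in $\Theta^+$ stays in $\Theta$ apart from its first and last $L$ steps. Hence $\Theta^+$ has height at most one, and it is realisable by Proposition~\ref{prop:one}. By Lemma~\ref{lem:basic}, we may replace $X$ by a cover and assume that $\Theta^+$ has a naming and that $X$ has no loops.

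For an edge $e$, let $N(e)$ be the set of names of the points which $e$ carries in $\Theta$. Then $|N(e)|\leq M$. Given a reduced walk $e_1\cdots e_L$ and a name $\nu$, put $I_\nu=\{j:\nu\in N(e_j)\}$. We claim that
\begin{equation}\label{eq:int}
\text{each $I_\nu$ is an interval, and $|I_\nu\cap I_\mu|<\rho$ whenever $\nu\neq\mu$.}
\end{equation}
Indeed, let $j<k$ belong to $I_\nu$. In $\Theta^+$, the walk $e_j\cdots e_k$ carries every point of $\Theta$ over its initial vertex, in particular the one named $\nu$. This lift ends at the point named $\nu$, which belongs to $\Theta$ because $k\in I_\nu$. So the lift stays in $\Theta$, and $I_\nu$ is an interval. The segment indexed by $I_\nu\cap I_\mu$ then carries two points of $\Theta$, which proves~\eqref{eq:int}.

\medskip
Suppose that $\Gamma$ is not realisable, and let $Z\subseteq X$ be a minimal subgraph such that $\Gamma|Z$ is not realisable. By Lemma~\ref{lem:basic}, $Z$ is connected and contains a cycle, so it has at least two edges. Given an edge $e$ of $Z$, let $Z_1$ be $Z$ without $e$. Let $Z_2$ consist of $e$ and the projections of all components of $(\Gamma|Z)^{(h)}$ which have an edge over $e$. The system $\Gamma|Z$ is admissible, and $\Gamma|Z_1$ is realisable by minimality. By Lemma~\ref{lem:glue}, $\Gamma|Z_2$ is not realisable, and so $Z_2=Z$. It follows that
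\begin{equation}\label{eq:meet}
N(e)\cap N(f)\neq\emptyset\quad\text{for all edges $e,f$ of $Z$.}
\end{equation}

Fix a reduced walk of length $L$ in $Z$. By~\eqref{eq:meet}, for every edge $f$ of $Z$ the intervals $I_\mu$ with $\mu\in N(f)$ cover $[L]$. In particular, $|I_\nu|\geq L/M=M\rho$ for some name $\nu$. By~\eqref{eq:int}, $I_\nu$ cannot be covered by the intervals of at most $M$ other names. Hence $\nu\in N(f)$ for every edge $f$ of $Z$.

The $h$-sets named $\nu$ therefore form a subsystem $\Delta$ of $\Gamma|Z$ in which every edge acts as a bijection between fibres. So $\Gamma|Z$ is the disjoint union of $\Delta$ and the system $\Delta'$ on the remaining points. Identifying the fibres of $\Delta$ along a spanning tree of $Z$ gives a realisation of $\Delta$ by the group of permutations induced by closed walks. This group is in $\V$ by admissibility. A walk which carries a point of $\Delta'$ carries $h+1$ points of $\Gamma$, so $\Delta'$ has height zero and is realisable as well. By Lemma~\ref{lem:basic}(\ref{b:union}), this contradicts the choice of $Z$.
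\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:perm}]
If (\ref{perm:1}) holds, then the group in (\ref{perm:2}) is a subgroup of a quotient of the setwise stabiliser of $S$ in $G$, so it lies in $\V$. Conversely, consider the graph with one vertex and one loop for each member of $\mathcal P$, and the system over it with fibre $A$ given by $\mathcal P$. Condition (\ref{perm:2}) says that this system is admissible, and (\ref{perm:1}) says that it is realisable. So Proposition~\ref{prop:all} applies.
\end{proof}

\subsection{Closed subgroups of free groups}
\begin{proof}[Proof of Corollary~\ref{cor:free}]
Let $H$ be closed and let $K/(K\cap H)$ be finite. There is a normal subgroup $N$ with $F/N\in\V$ such that $HN$ misses a representative of each non-trivial coset of $K\cap H$ in $K$. Then $K\cap N\leq K\cap H$, so $K$ acts on the cosets through $K/(K\cap N)\in\V$.

Conversely, assume the condition in (1). By conjugation, every subgroup of $F$ induces a group from $\V$ on each of its finite orbits in $F/H$, and hence on each finite invariant set. Given $g\notin H$, let $A\subseteq F/H$ be the finite set of cosets visited when $g$ and the generators of $H$ are applied to the coset $H$ letter by letter. The basis of $F$ induces partial permutations of $A$ which satisfy Theorem~\ref{thm:perm}(\ref{perm:2}). Extending them, we get an action of $F$ through a group in $\V$ with a point which is fixed by $H$ and moved by $g$. Thus $H$ is closed.

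If $H$ is malnormal and $K/(K\cap H)$ is finite, then $K\leq H$. Indeed, for $k\in K\setminus H$, the group $H\cap kHk^{-1}$ would contain a finite index subgroup of the infinite group $K$. This gives (2).

For extension-closed $\V$, the closure of $H$ is the smallest of the subgroups defined by those folded quotients of the Stallings graph of $H$ whose partial permutations satisfy Theorem~\ref{thm:perm}(\ref{perm:1}), see~\cite{RZ,MSW}. There are finitely many quotients, and condition (\ref{perm:2}) of that theorem can be tested for each of them. This gives (3).
\end{proof}

\section{EPPA and ample generics for tournaments}\label{sec:tour}
Fix a finite tournament $\str A$. An involution would reverse an edge, so $\Aut(\str S)$ has odd order for every subtournament $\str S$. To obtain coherence we combine Theorem~\ref{thm:perm} with a form of the Kaloujnine--Krasner embedding into a wreath product.

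\begin{lemma}\label{lem:split}
There is a permutation group $G$ of odd order on a finite set $B\supseteq A$ such that every partial automorphism of $\str A$ extends to an element of $G$, and for every $\str S\subseteq\str A$ there is a homomorphism $\sigma_S\colon\Aut(\str S)\to G$ such that $\sigma_S(b)$ extends $b$ for every $b$.
\end{lemma}
\begin{proof}
Apply Theorem~\ref{thm:perm} to groups of odd order and to the set of all partial automorphisms of $\str A$. This gives $G$ and $B$ with the first property.

Let $Q=\Aut(\str S)$, and choose an extension $\hat a\in G$ of each $a\in Q$. Replace $G$ by the permutation group which $G\wr Q$ induces on $B^Q$. It has odd order. Identify $B$ with the constant functions and $G$ with the diagonal subgroup, so that all extensions and homomorphisms found so far are preserved. For $b\in Q$ and $f\in B^Q$ put
$$(\sigma_S(b)f)(a)=\hat a\,\bigl(\widehat{b^{-1}a}\bigr)^{-1}f(b^{-1}a).$$
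This defines a homomorphism into the new group, because the middle factors cancel in a composition. If $f$ is constant with value $u\in S$, then the right-hand side is $a(b^{-1}a)^{-1}u=bu$ for every $a$. So $\sigma_S(b)$ extends $b$. Repeat this for every $\str S$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $G$ and $B$ from Lemma~\ref{lem:split}. Since $|G|$ is odd, no orbit of $G$ on ordered pairs of distinct points is its own reverse. All edges of $\str A$ lie in one orbit, because any edge is sent to any other by a partial automorphism. Choose one from each two mutually reverse orbits, including this one. The union of the chosen orbits is a tournament $\str B$ which contains $\str A$ and satisfies $G\leq\Aut(\str B)$.

Choose a representative of each isomorphism class of subtournaments of $\str A$. For each $\str T\subseteq\str A$ with representative $\str S$, fix an isomorphism $\varphi_T\colon\str S\to\str T$ and an extension $g_T\in G$ of $\varphi_T$. For a partial automorphism $f\colon\str T\to\str T'$ put
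$$\Psi(f)=g_{T'}\,\sigma_S(\varphi_{T'}^{-1}f\varphi_T)\,g_T^{-1}.$$
Then $\Psi(f)$ extends $f$, and $\Psi$ respects composition because $\sigma_S$ is a homomorphism.
\end{proof}

The passage from EPPA to ample generics is standard.

\begin{proof}[Proof of Corollary~\ref{cor:ample}]
Amalgamate tournaments $\str B_1$ and $\str B_2$ over their (possibly empty) intersection $\str A$ by directing all new edges from $B_1\setminus A$ to $B_2\setminus A$. If automorphisms of $\str B_1$ and $\str B_2$ preserve $A$ and agree on it, then their union is an automorphism of the amalgam. This is the amalgamation property with automorphisms. Together with EPPA it implies ample generics, and hence the small index property, by the results of Kechris and Rosendal~\cite{KR} (see~\cite[Section~4.1]{HJKS} for this formulation). Coherent EPPA gives a dense locally finite subgroup by a theorem of Siniora and Solecki~\cite{SS}.
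\end{proof}

\section{Two classes without EPPA}\label{sec:neg}
Theorem~\ref{thm:neg} follows from the two propositions below.

\subsection{Omitting independent sets}
\begin{prop}\label{prop:indep}
For every $k\geq3$ there is a directed graph $\str A$ on $k+1$ vertices with no independent set of size $k$ such that every finite directed graph which is an EPPA-witness for $\str A$ has such a set.
\end{prop}
\begin{proof}
Let $\str A$ be the bipartite tournament with parts $\{c_1,\ldots,c_{k-2},y\}$ and $\{u,u'\}$, and with edges $c_i\to u$, $c_i\to u'$, $y\to u$ and $u'\to y$. In a finite EPPA-witness, let $g$ be an automorphism which fixes every $c_i$ and exchanges $u$ with $u'$. No odd power of $g$ fixes $y$, so the $g$-orbit of $y$ has even length $2m$. Then $g^m$ exchanges $y$ with $y'=g^m(y)\neq y$, so these two vertices are not adjacent. Since $g^m$ fixes every $c_i$, the set $\{c_1,\ldots,c_{k-2},y,y'\}$ is independent and has size $k$.
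\end{proof}

\subsection{Double covers}
The \emph{double cover} $D(\str T)$ of a tournament $\str T$ has vertex set $T\times\Z_2$. For every edge $x\to y$ of $\str T$ and every $a\in\Z_2$, it has the edges $(x,a)\to(y,a)$ and $(y,a)\to(x,a+1)$. Its non-adjacent pairs are the \emph{antipodal pairs} $\{x\}\times\Z_2$, and any two of these induce a directed $4$-cycle.

We use the following theorem of Gorenstein and Walter~\cite{GW}, whose cyclic case is due to Burnside. Let $G$ be a finite group with cyclic or dihedral Sylow $2$-subgroups (including $\Z_2^2$), and let $K$ be its largest normal subgroup of odd order. Then $G/K$ is a $2$-group, or $\Alt(7)$, or a subgroup of $\mathrm{P\Gamma L}_2(q)$ for an odd prime power $q$. In each case the Sylow $3$-subgroups of $G/K$ are metabelian, since those of $\mathrm{PGL}_2(q)$ are abelian and $\mathrm{P\Gamma L}_2(q)/\mathrm{PGL}_2(q)$ is cyclic.

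\begin{prop}
Let $\str T$ be the lexicographic product of three directed triangles. No substructure of a finite double cover is an EPPA-witness for $D(\str T)$.
\end{prop}
\begin{proof}
Suppose that there is such a witness. Its automorphisms extend to the double cover obtained by adding the missing antipodes, so we may assume that it is $D(\str U)$ for a finite tournament $\str U\supseteq\str T$.

Let $z$ be the central automorphism which exchanges the vertices of every antipodal pair. As observed by Babai and Cameron~\cite{BC}, $z$ is the only involution in $\Aut(D(\str U))$. Indeed, an involution cannot reverse an edge, so it preserves each antipodal pair, and it cannot fix one pair pointwise while flipping another. The Sylow $2$-subgroups of $\Aut(D(\str U))$ are thus cyclic or generalised quaternion, and those of $G=\Aut(D(\str U))/\langle z\rangle$ are cyclic or dihedral. The group $G$ acts on $U$, viewed as the set of antipodal pairs. Its point stabilisers are isomorphic to vertex stabilisers in $\Aut(D(\str U))$, so they have odd order.

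Let $K$ be the largest normal subgroup of $G$ of odd order, and let $x\neq y\in T$. Extending a rotation of the $4$-cycle over $x$ and $y$ and taking an odd power, we get a $2$-element $g\in G$ which exchanges $x$ and $y$. If $x$ and $y$ were in the same $K$-orbit, then $g$ would preserve this orbit. The orbit has odd size, so $g$ would fix a point, which is impossible. Hence the points of $T$ lie in distinct $K$-orbits.

Let $G_T$ be the setwise stabiliser of $T$. Then $K\cap G_T$ fixes $T$ pointwise, so the group induced by $G_T$ on $T$ is a quotient of a subgroup of $G/K$. Its $3$-subgroups are therefore metabelian. However, by EPPA it contains the iterated wreath product $\Z_3\wr\Z_3\wr\Z_3\leq\Aut(\str T)$, which has derived length three.
\end{proof}

\section{Conclusion}
The question of~\cite{HJKS} on witnesses with bounded independent sets was posed for every $k\geq 2$. Theorem~\ref{thm:main} answers it for $k=2$. For larger $k$, Proposition~\ref{prop:indep} only shows that the bound has to increase, and the following remains open.

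\begin{question}[\cite{HJKS}]
Let $k\geq3$. Is there $\ell>k$ such that every finite directed graph with no independent set of size $k$ has a finite EPPA-witness with no independent set of size $\ell$?
\end{question}

We needed many primes only for the Paley tournaments in Lemma~\ref{lem:paley}. In all other places one odd prime would do. Since Theorem~\ref{thm:perm} fails for $p$-groups, it is natural to ask where the boundary lies.

\begin{question}
For which extension-closed pseudovarieties does the equivalence in Theorem~\ref{thm:perm} hold? Can finitely many primes suffice?
\end{question}

Finally, our witnesses come from long towers of wreath products, and we have made no attempt to keep them small.

\begin{question}
How large must a tournament be in order to be an EPPA-witness for the transitive tournament on $n$ vertices?
\end{question}

\end{document}
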